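\documentclass[reqno,11pt]{article}
\usepackage[margin=1.15in,a4paper]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\LL}{\mathcal L}
\newcommand{\EE}{\mathcal E}
\newcommand{\OO}{\mathcal O}
\newcommand{\BB}{\mathcal B}
\newcommand{\R}{\mathbb R}
\newcommand{\FF}{\mathbb F}
\newcommand{\KK}{\mathbb K}
\newcommand{\dr}{\mathrm d}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Vol}{\operatorname{Vol}}

\begin{document}
\title{Spectral asymptotics for linear elasticity:\\
the two-term law for bodies of arbitrary shape}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the eigenvalue counting function of an arbitrary smooth elastic body in $\R^d$ has a two-term asymptotic expansion for almost every homogeneous material, under Dirichlet, free or mixed boundary conditions, with no hypothesis on billiard trajectories. For a given generic crystal, and for every anisotropic cubic crystal, the expansion holds for almost every orientation of the body. For an isotropic material it holds for almost every linear image of the body, and for every strictly convex analytic body.
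\end{abstract}

{\small\tableofcontents}

\section{Introduction}

The problem of counting the natural frequencies of an elastic solid goes back to Debye \cite{Debye} and Weyl \cite{Weyl}. For isotropic materials the candidate for the second asymptotic term is known explicitly, by the work of Capoferri, Friedlander, Levitin and Vassiliev \cite{CFLV} and of Capoferri and Mann \cite{CM}. Both papers record as open the question whether the counting function actually has a second term. The available criterion requires that periodic and dead-end trajectories of a branching billiard be negligible, and this has been checked only for special shapes. Our purpose is to prove the two-term law with no restriction on the shape, at the price of excluding a null set of materials.

Subsections~\ref{s:op} and~\ref{s:bvp} fix the setting, and subsection~\ref{s:main} contains the results. Section~\ref{s:proof} gives the proof. We first estimate the contribution of short times (subsection~\ref{s:short}), then show that long times contribute nothing if periodic trajectories are negligible (subsection~\ref{s:long}), and finally prove that they are negligible (subsection~\ref{s:per}). Section~\ref{s:ex} treats cubic crystals and convex analytic isotropic bodies.

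\subsection{The operator of linear elasticity}\label{s:op}

A \emph{body} $M\subset\R^d$, $d\ge2$, is the closure of a bounded connected open set with $C^\infty$ boundary. A \emph{material} is a constant real tensor $C_{ijkl}=C_{jikl}=C_{klij}$ which is positive definite on symmetric matrices. Materials form an open cone in a finite-dimensional space, which we equip with Lebesgue measure. Summing over repeated indices, put
\[
\EE(u,v):=\int_M C_{ijkl}\,\partial_ju_i\,\overline{\partial_lv_k}\,\dr x,
\qquad (\LL u)_i:=-C_{ijkl}\,\partial_j\partial_lu_k .
\]
The symbol $A(p)_{ik}:=C_{ijkl}p_jp_l$ of $\LL$ is positive definite for real $p\ne0$. We do not assume that its eigenvalues have constant multiplicity. The dot product is extended bilinearly to complex vectors.

\begin{defn}\label{d:mat}
A material is \emph{regular} if $\det(A(p)-\sigma I)$ is a product of polynomials $F(p,\sigma)$ for each of which $F(p,0)$ is square-free. It is \emph{of crystalline type} if the polynomials $\det A$ and $\nabla\det A\cdot\nabla\det A$ are coprime.
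\end{defn}

A material of crystalline type is regular, with a single factor. Almost every material is of crystalline type, and so is every anisotropic cubic crystal in $\R^3$ (Proposition~\ref{p:cryst}). An isotropic material with Lam\'e parameters $\lambda,\mu$ is regular, with factors $\mu\,p\cdot p-\sigma$ and $(\lambda+2\mu)\,p\cdot p-\sigma$.

\subsection{Boundary value problems}\label{s:bvp}

As in \cite{CM}, we consider four sets of boundary conditions $\aleph\in\{\mathrm{Dir},\mathrm{free},\mathrm{DF},\mathrm{FD}\}$. They are obtained by restricting $\EE$ to the space $\mathcal V_\aleph\subset H^1(M;\mathbb C^d)$ of fields for which, respectively, all components, no components, the tangential components, or the normal component vanish on $\partial M$. By Korn's inequality each choice gives a self-adjoint elliptic problem. Denote its eigenvalues by $\Lambda_k=\omega_k^2$, $\omega_k\ge0$, choose real orthonormal eigenfunctions $u_k$, and put
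\[
P:=\sqrt{\LL},\qquad N_\aleph(\Lambda):=\#\{k:\Lambda_k<\Lambda\}.
\]
We write $P_0$ for the analogue of $P$ on $\R^d$, and $\|\cdot\|_U$ for the norm in $L^2(U\cap M)$. The following facts are standard.

\begin{fact}\label{f}
\begin{enumerate}[(i)]
\item The operator $\cos tP$ propagates supports with speed at most a constant $c$.
\item $\sum_{\omega_k\le\omega}|u_k(x)|^2\le C(1+\omega)^d$ for all $x\in M$.
\item $\|\nabla u_k\|_{B(x,r)}\le C(\omega_k+r^{-1})\|u_k\|_{B(x,2r)}$ for $0<r\le1$.
\item There are constants $a$ and $B_\aleph$ such that, as $t\to0^+$,
\[
\sum_ke^{-t\Lambda_k}=\Gamma(\tfrac d2+1)\,a\Vol(M)\,t^{-d/2}
+\Gamma(\tfrac{d+1}2)\,B_\aleph\,t^{-(d-1)/2}+o(t^{-(d-1)/2}).
\]
Here $a\omega^d$ is the integrated density of states of $P_0$.
\end{enumerate}
\end{fact}

Parts (i)--(iii) are the energy estimate, the Sobolev inequality combined with elliptic regularity, and the Caccioppoli inequality. For (iv) see \cite{Gr}.

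\subsection{Statement of the problem and main results}\label{s:main}

The problem is to decide whether
\begin{equation}\label{weyl}
N_\aleph(\Lambda)=a\Vol(M)\,\Lambda^{d/2}+B_\aleph\,\Lambda^{(d-1)/2}
+o\big(\Lambda^{(d-1)/2}\big)\qquad\text{as }\Lambda\to+\infty .
\end{equation}

For the Laplacian, Ivrii \cite{Iv80} proved the analogue of \eqref{weyl} assuming that periodic billiard trajectories have measure zero. This assumption is known for convex analytic domains \cite{Va}, for Baire-generic smooth domains \cite{PS} and for very general planar algebraic tables \cite{Wei}. The case of all smooth domains is listed as open in the recent survey \cite{Kr}.

In elasticity a ray splits at the boundary, and the billiard branches. For symbols of constant multiplicity Vassiliev \cite[Theorem~6.1]{Va} proved \eqref{weyl} under two conditions: nonperiodicity, and negligibility of dead-end trajectories, that is, of those with infinitely many reflections in finite time. For branching billiards the second condition is not automatic \cite{VS,SV}. Ivrii \cite{Iv84} treats general systems, also under dynamical assumptions.

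Our main result has no dynamical hypothesis.

\begin{thm}\label{t:main}
Let $M\subset\R^d$ be any body. The following hold for all four sets of boundary conditions.
\begin{enumerate}[(a)]
\item For almost every material, $M$ satisfies \eqref{weyl}.
\item For every material of crystalline type, $gM$ satisfies \eqref{weyl} for almost every $g\in\mathrm{SO}(d)$.
\item For every regular material, in particular every isotropic one, $gM$ satisfies \eqref{weyl} for almost every $g\in\mathrm{GL}(d,\R)$.
\end{enumerate}
\end{thm}

To state the two halves of the proof we describe the billiard. The \emph{slowness surface} is $S:=\{p\in\R^d:\det(A(p)-I)=0\}$. Let $S_{\mathrm{reg}}$ be its open subset, of full surface measure, near whose points the eigenvalue $1$ continues to an analytic eigenvalue $\sigma(p)$ of constant multiplicity. The group velocity is $v(p):=\frac12\nabla\sigma(p)$. It satisfies $p\cdot v=1$, and we may assume $|v|\le c$.

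A \emph{chord} is a maximal open segment in the interior of $M$, transversal to $\partial M$ at both ends, which carries a momentum $p\in S_{\mathrm{reg}}$ and is traversed with velocity $v(p)$. A \emph{trajectory} is a finite sequence of chords, each starting where the previous one ends, such that the jumps of momentum are normal to $\partial M$. A point of $M\times S$ is \emph{periodic} if some trajectory leads from it back to itself.

\begin{thm}\label{t:crit}
For any body and any material, \eqref{weyl} holds if the periodic points have measure zero in $M\times S$.
\end{thm}

\begin{thm}\label{t:per}
Suppose that the material is regular and $G=\mathrm{GL}(d,\R)$, or that it is of crystalline type and $G=\mathrm{SO}(d)$. Then for any body $M$ and almost every $g\in G$ the periodic points of $gM$ have measure zero.
\end{thm}

Some comments on these statements are in order.
\begin{enumerate}[(i)]
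\item In Theorem~\ref{t:main}(a) and (b) the shape is not perturbed at all. Transversality arguments such as that of \cite{PS} deform the boundary separately near each reflection point. Here finitely many parameters must deal with trajectories of every length.

\item Theorem~\ref{t:crit} assumes nothing about dead ends, multiplicities or the convexity of $S$. This is needed because slowness surfaces of crystals commonly have conical points and non-convex sheets.

\item For isotropic materials $B_\aleph=b_\aleph\Vol_{d-1}(\partial M)$, with $b_\aleph$ computed in \cite{CFLV,CM}. We do \emph{not} prove \eqref{weyl} for every prescribed isotropic body: the exceptional sets above depend on $M$, and the one in (c) could contain the identity. For strictly convex analytic bodies there is no exception (Proposition~\ref{p:conv}).

\item The short-time estimate is a version of Ivrii's dilation argument \cite{Iv80,Iv84}, applied at all scales in the spirit of Seeley \cite{Se}. The bound $O(\Lambda^{(d-1)/2})$ for the one-term remainder, obtained on the way, is known \cite{Iv84}. Semiclassical measures at a boundary were developed in \cite{GL} and, for the Lam\'e system, in \cite{BL}. The idea of continuing a family of periodic trajectories to complex null directions was used by Glutsyuk \cite{Gl} for odd periods in planar algebraic billiards. A smooth boundary has no complex continuation, so we continue its Taylor series with respect to a non-archimedean absolute value.
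\end{enumerate}

\section{Proof of Theorem~\ref{t:main}}\label{s:proof}

We write $\psi(s)=\int\hat\psi(t)e^{-its}\dr t$, and call $\psi$ \emph{band-limited} if $\hat\psi\in C_c^\infty(\R)$. Fix an even band-limited $\rho\ge0$, positive on $[-1,1]$, with $\int\rho=1$ and $\supp\hat\rho\subset[-1,1]$.

\subsection{Short times}\label{s:short}

Given a frequency $\omega$ and a time scale $\tau$, put
\[
\alpha_k:=\tau(\omega_k-\omega),\qquad m_k:=(1+|\alpha_k|)^{-d-2}.
\]

\begin{lem}\label{l:comm}
Let $\psi$ be band-limited with $\int\psi=0$. There is a constant $C$ such that, for $\omega^{-1}\le\tau\le1$ and every smooth real function $\chi$ with $|\chi|\le1$,
\[
\Big|\sum_k\psi(\alpha_k)(\chi u_k,u_k)\Big|
\le C\Big(\tau+\frac1{\tau\omega}+\frac{\|\nabla\chi\|_\infty}\omega\Big)\sum_km_k\|u_k\|_U^2,
\]
where $U$ is the $C\tau$-neighbourhood of $\supp\chi$.
\end{lem}

\begin{proof}
Using a partition of unity at scale $\tau$, we may assume that $\supp\chi$ has diameter at most $\tau$. Write $\psi=\varphi'$ with $\varphi$ band-limited, and put
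\[
f(s):=\varphi(\tau(s-\omega))+\varphi(\tau(-s-\omega)),\qquad
f_{kl}:=\frac{f(\omega_l)-f(\omega_k)}{\omega_l^2-\omega_k^2},
\]
with the limiting value if $\omega_k=\omega_l$. Then
\begin{equation}\label{divdiff}
|f_{kl}|\lesssim\tau\,\frac{(1+|\alpha_k|)^{-d-3}+(1+|\alpha_l|)^{-d-3}}{\omega+\omega_k+\omega_l}.
\end{equation}
For $\omega_k+\omega_l\ge\omega/2$ this follows from the rapid decay of $\varphi$ and $\varphi'$. Otherwise, as $f$ is even, it follows from $|f_{kl}|\le\sup_{[0,\omega/2]}|f''|$.

Choose a closed ball $B$ of radius $O(\tau)$ containing all points which can be reached from $\supp\chi$ at speed $c$ in times belonging to $\supp\hat f$. We may assume that $B$ either misses $\partial M$ or has its centre $x_0$ on $\partial M$.

In the first case take a vector field $X$ supported in the interior of $M$ and equal to $x-x_0$ on $B$, and put $O=I$. In the second case take $X$ tangent to $\partial M$, supported in a boundary chart, with $X(x_0)=0$ and $\nabla X(x_0)=I$. Let $O(x)$ then be an orthogonal matrix whose last column is normal on $\partial M$. Both can be chosen with derivatives bounded uniformly in $x_0$. The operator
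\[
V:=O\,(X\cdot\nabla+\tfrac12\operatorname{div}X)\,O^{T}
\]
is skew-symmetric and preserves the smooth elements of $\mathcal V_\aleph$. Integration by parts along $X$ gives
\[
\EE(Vu,v)+\EE(u,Vv)=2\EE(u,v)+\mathcal R(u,v),
\]
where $\mathcal R$ is a symmetric first-order form whose integrand on $B$ is $O(\tau|\nabla u||\nabla v|+|u||\nabla v|+|\nabla u||v|)$. Hence
\[
(\omega_l^2-\omega_k^2)(Vu_k,u_l)=2\omega_k^2\delta_{kl}+\mathcal R(u_k,u_l).
\]
Multiply by $f_{kl}\chi_{kl}$, where $\chi_{kl}:=(\chi u_k,u_l)$, and sum. Since $[V,\chi]=X\cdot\nabla\chi$, Parseval's identity gives
\begin{equation}\label{virial}
\sum_k\omega_kf'(\omega_k)\chi_{kk}
=\sum_kf(\omega_k)\big((X\cdot\nabla\chi)u_k,u_k\big)-\sum_{k,l}f_{kl}\chi_{kl}\mathcal R(u_k,u_l).
\end{equation}
The sums converge absolutely, by \eqref{divdiff} and the Cauchy--Schwarz inequality used as below.

For fixed $l$ we have $\sum_kf_{kl}\chi_{kl}u_k=f_l(P)\chi u_l$, where $f_l(s)=(f(s)-f(\omega_l))/(s^2-\omega_l^2)$. This function is even, integrable, and entire of the same exponential type as $f$. By the Paley--Wiener theorem and Fact~\ref{f}(i), $f_l(P)\chi u_l$ is supported in $B$. So in \eqref{virial} we may replace $\mathcal R$ by the integral $\mathcal R_B$ over $B$.

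Fact~\ref{f}(iii) and $\tau\omega\ge1$ give
\[
|\mathcal R_B(u_k,w)|\lesssim\tau(\omega+\omega_k)\|u_k\|_U\,(\|\nabla w\|+\omega\|w\|).
\]
By Korn's inequality and duality,
\[
\sum_l\frac{|\mathcal R_B(u_k,u_l)|^2}{(\omega+\omega_l)^2}\lesssim\tau^2(\omega+\omega_k)^2\|u_k\|_U^2,
\qquad\text{while}\qquad \sum_l|\chi_{kl}|^2\le\|u_k\|_U^2 .
\]
By \eqref{divdiff}, symmetry in $k,l$ and Cauchy--Schwarz in $l$, the double sum in \eqref{virial} is $O(\tau^2\omega\sum m_k\|u_k\|_U^2)$. Finally, $|X\cdot\nabla\chi|\lesssim\tau\|\nabla\chi\|_\infty$ and $\omega_kf'(\omega_k)=\tau\omega\psi(\alpha_k)+O(m_k)$. It remains to divide \eqref{virial} by $\tau\omega$.
\end{proof}

Let $M_\varepsilon$ be the $\varepsilon$-neighbourhood of $\partial M$.

\begin{lem}\label{l:win}
For $x\in M$, $0<\tau\le1$ and $\omega\ge0$,
\begin{equation}\label{window}
\sum_km_k\|u_k\|_{B(x,\tau)}^2\lesssim(1+\tau\omega)^{d-1}.
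\end{equation}
Moreover,
\begin{equation}\label{layer}
\limsup_{\omega\to\infty}\ \omega^{1-d}\sum_{|\omega_k-\omega|\le1}\|u_k\|_{M_\varepsilon}^2\lesssim\sqrt\varepsilon .
\end{equation}
\end{lem}

\begin{proof}
Put $D_\chi(\tau):=\tau\sum_k\rho(\tau(\omega_k-\omega))(\chi u_k,u_k)$. Lemma~\ref{l:comm} with $\psi=\rho-\frac12\rho(\cdot/2)$ estimates $D_\chi(\tau)-D_\chi(\tau/2)$.

For $0<\eta\le1$ let $K_\eta$ be the supremum, over $x$, $\omega$ and $\tau\le\tau_0$, of the left side of \eqref{window} divided by $(1+\tau\omega)^{d-1}(1+\eta\tau\omega)$. It is finite by Fact~\ref{f}(ii). Let $L\ge2$ and $\tau\omega\ge L$, and let $\chi\ge0$ be a cutoff at scale $\tau$ equal to $1$ on $B(x,\tau)$. For $L/\omega\le\tau'\le\tau$, covering by balls of radius $\tau'$ gives
\[
|D_\chi(\tau')-D_\chi(\tau'/2)|\lesssim\Big(\tau'+\frac1{\tau'\omega}\Big)K_\eta\,\tau^d\omega^{d-1}(1+\eta\tau\omega).
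\]
For $L/(2\omega)\le\tau'<L/\omega$, Fact~\ref{f}(ii) gives $D_\chi(\tau')\lesssim L\tau^d\omega^{d-1}$. Summing over $\tau'=2^{-j}\tau$, we obtain
\[
\sum_{|\alpha_k|\le1}\|u_k\|^2_{B(x,\tau)}\lesssim\big(L+(\tau_0+L^{-1})K_\eta\big)(1+\tau\omega)^{d-1}(1+\eta\tau\omega).
\]
By Fact~\ref{f}(ii) this also holds for $\tau\omega<L$. Summing over translated frequency intervals gives $K_\eta\lesssim L+(\tau_0+L^{-1})K_\eta$. For small $\tau_0$ and large $L$ this bounds $K_\eta$ independently of $\eta$. Letting $\eta\to0$ proves \eqref{window} for $\tau\le\tau_0$, and a covering argument gives the remaining $\tau$.

In particular,
\begin{equation}\label{layer0}
\sum_km_k\|u_k\|_{M_{C\tau}}^2\lesssim\omega^{d-1}\qquad(\omega^{-1}\le\tau\le1).
\end{equation}
Now let $\chi\ge0$ equal $1$ on $M_\varepsilon$ and be supported in $M_{2\varepsilon}$. By \eqref{layer0}, $D_\chi(\tau)\lesssim\varepsilon\omega^{d-1}$ for $\varepsilon/2\le\tau\le\varepsilon$. For $\varepsilon\le\tau\le\sqrt\varepsilon$ we have $|D_\chi(\tau)-D_\chi(\tau/2)|\lesssim(\tau^2+o(1))\omega^{d-1}$ as $\omega\to\infty$. Hence $D_\chi(\sqrt\varepsilon)\lesssim(\varepsilon+o(1))\omega^{d-1}$, which implies \eqref{layer}.
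\end{proof}

\begin{prop}\label{p:red}
The expansion \eqref{weyl} holds provided that
\begin{equation}\label{long}
\sum_k\psi(\omega_k-\omega)=o(\omega^{d-1})\qquad\text{whenever }\hat\psi\in C_c^\infty(0,\infty).
\end{equation}
\end{prop}

\begin{proof}
Put $R(s):=N_\aleph(s^2)-a\Vol(M)s^d$ for $s>0$, extend $R$ as an odd function, and let $R_\tau:=R*\tau\rho(\tau\,\cdot)$. Then
\[
R_\tau(\omega)-R_{\tau/2}(\omega)=\int\psi(\tau(s-\omega))\,\dr R(s)
\]
for a fixed odd band-limited $\psi$. The right side is the integral over $M$ of the difference between the pointwise traces of $f(P)$ and $f(P_0)$, where $f(s)=\psi(\tau(s-\omega))+\psi(\tau(-s-\omega))$. By Fact~\ref{f}(i) this difference vanishes outside $M_{C\tau}$, so we may insert a smooth cutoff to such a layer. The term with $P$ is estimated by Lemma~\ref{l:comm} and \eqref{layer0}. The term with $P_0$ is $O(\omega^{d-2}/\tau)$, because $\int\psi=0$. Thus
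\begin{equation}\label{dyadic}
|R_\tau(\omega)-R_{\tau/2}(\omega)|\lesssim\Big(\tau+\frac1{\tau\omega}\Big)\omega^{d-1}
\qquad(\omega^{-1}\le\tau\le1).
\end{equation}

Similarly, $R_{1/\omega}(\omega)$ is such a difference of traces for a fixed even band-limited function of $s/\omega$. By Fact~\ref{f}(i) and (ii) it is $O(\omega^{d-1})$. By \eqref{window}, $R-R_\tau=O(\omega^{d-1})$ for $\frac12\le\tau\le1$. Summing \eqref{dyadic}, we see that $r(s):=s^{1-d}R(s)$ is bounded for $s\ge1$. Put $r=0$ on $(0,1)$.

Fact~\ref{f}(iv) says that
\[
\int_0^\infty r(\omega s)\,k(s)\,\dr s\to B_\aleph\int_0^\infty k(s)\,\dr s
\]
for $k(s)=s^de^{-s^2}$. The Mellin transform of this kernel has no zeros, so by Wiener's Tauberian theorem the same holds for every $k\in L^1(0,\infty)$. Therefore, for fixed $L\ge1$,
\begin{equation}\label{wide}
\lim_{\omega\to\infty}\omega^{1-d}R_{L/\omega}(\omega)=B_\aleph+O(1/L).
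\end{equation}

By \eqref{window}, the measures $\omega^{1-d}\sum_k\delta_{\omega_k-\omega}$ are uniformly tempered, and each of their limit points has uniformly bounded mass on unit intervals. By \eqref{long} and its complex conjugate, the Fourier transform of a limit point is supported at $0$. So every limit point is a multiple of Lebesgue measure. Now $R(\omega)-R_\tau(\omega)$ is the integral against $\dr R(s)$ of an odd, rapidly decaying function of $s-\omega$ with a single jump. It is therefore $o(\omega^{d-1})$, uniformly for $\tau\in[\tau_0,2\tau_0]$ with $\tau_0>0$ fixed.

Choose $\tau=2^jL/\omega$ in this interval. By \eqref{dyadic} and \eqref{wide},
\[
\limsup_{\omega\to\infty}|r(\omega)-B_\aleph|\lesssim\tau_0+1/L .
\]
Let $\tau_0\to0$ and $L\to\infty$.
\end{proof}

\subsection{Long times}\label{s:long}

In this subsection we prove Theorem~\ref{t:crit}. We use only conservation of energy at the boundary, and never the reflection coefficients.

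Let $\dr z=\dr x\,\dr S(p)/|v(p)|$ be Liouville measure on $M\times S$. By Sard's theorem almost every $z$ lies on a chord, whose duration we denote by $T(z)$. The set of chords carries the \emph{flux measure} $|v\cdot n|\,\dr S(x)\,\dr S(p)/|v|$, where $n$ is the unit normal. It may be computed at either endpoint, and it corresponds to symplectic volume under the finite-to-one projection to $T^*\partial M$.

Since $|(x'-x)\cdot n(x)|\lesssim|x'-x|^2$ for $x,x'\in\partial M$, we have $|v\cdot n|\lesssim T$ at the ends of a chord. Hence
\begin{equation}\label{flux}
1/T\ \text{ is integrable with respect to the flux measure.}
\end{equation}

Put $h:=1/\omega$. Let $\kappa$ be real and band-limited, and let $Q=Q_h$ be operators of norm at most $2$ from a Hilbert space to $L^2(M;\mathbb C^d)$. Consider
\begin{equation}\label{wave}
u(t):=h^{(d-1)/2}e^{-it(P-\omega)}\kappa(P-\omega)Q .
\end{equation}
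We regard this Hilbert--Schmidt operator as a square-integrable function on $M$ with values in a Hilbert space. By \eqref{window}, $u$, $h\nabla u$ and $h^2\LL u$ are bounded in $L^2$, and
\begin{equation}\label{schr}
2ih\,\partial_tu=(h^2\LL-1)u+O(h^2),\qquad(h^2\LL-1)u=O(h).
\end{equation}
All limits below are taken along subsequences. We pass to a semiclassical measure of $u$ in the interior of $M$, with $t$ as a parameter, and take its matrix trace.

\begin{lem}\label{l:meas}
This measure has the form $f(t,z)\,\dr t\,\dr z$ on $\R\times M\times S$, and:
\begin{enumerate}[(i)]
\item $\int f(t,z)\,\dr z=\lim\|u(0)\|^2$, and $(\partial_t+v\cdot\nabla_x)f=0$ along chords;
\item $f\le C_\kappa/T$, with $C_\kappa$ independent of $Q$;
\item at almost every point of $\R\times T^*\partial M$ the total incoming flux of $f$ equals its total outgoing flux.
\end{enumerate}
\end{lem}

\begin{proof}
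The measure is at most four times the stationary measure obtained for $Q=I$. By \eqref{layer} and Fact~\ref{f}(iii), neither $u$ nor $h\nabla u$ concentrates on $\partial M$. By interior ellipticity neither loses mass at infinite momentum. By \eqref{schr} the matrix-valued measure is supported over $S$ and polarised in $\ker(A(p)-I)$.

Let $q(x,hD)$ be a pseudodifferential operator, compactly microlocalised and with kernel supported in the interior. Suppose that $\cos tP$ and $\cos tP_0$ agree on its range modulo $O(h^\infty)$ for $|t|\le\tau\le1$. Majorise $\kappa^2$ by a rapidly convergent sum of integer translates of $\rho(\tau\,\cdot)$, with coefficients independent of $\tau$. Computing the resulting traces for $P_0$ in polar coordinates gives
\begin{equation}\label{free}
\limsup h^{d-1}\|q(x,hD)^*\kappa(P-\omega)\|_{\mathrm{HS}}^2\le\frac{C_\kappa}\tau\int|q|^2\,\dr z .
\end{equation}
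By Fact~\ref{f}(i) this applies to every $q$ with some $\tau>0$. So the measure is absolutely continuous, and in particular is carried by $S_{\mathrm{reg}}$. There the eigenprojection $\Pi(p)$ is smooth and $\Pi(hD)$ commutes with $A(hD)$, so \eqref{schr} gives the usual scalar transport equation. This proves (i), and defines $f$ at every time and at the endpoints of almost every chord.

Next take $q=q_0(x,p)\Pi(p)$, with $q_0$ supported very close to the midpoint of a chord. For $|t|\le\min(T/3,1)$ the free wave stays microlocally in the interior, so after a cutoff it solves the boundary value problem modulo $O(h^\infty)$. Then \eqref{free} bounds the stationary density by $C_\kappa/T$ near the midpoint. Since that density is constant along chords, (ii) follows.

For (iii), use boundary normal coordinates $(x',x_d)$ and an orthonormal frame adapted to $\partial M$. Let $B=b(t,x',x_d,hD_{x'})$ act componentwise in this frame, with $b$ scalar and compactly supported. Both $B$ and $B^*$ preserve $\mathcal V_\aleph$, so \eqref{schr} gives
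\[
\frac{\dr}{\dr t}(Bu,u)=((\partial_tB)u,u)+\frac h{2i}\big(\EE(u,B^*u)-\EE(Bu,u)\big)+O(h).
\]
By the tangential calculus, the second term on the right is a form in $u$ and $h\nabla u$ whose coefficients are bounded tangential operators. No integration by parts in $x_d$ is needed for this. As there is no concentration on $\partial M$, its limit is computed in the interior. Regarding $b$ as a function of $(t,x,p)$, we get
\[
\iint f\,(\partial_t+v\cdot\nabla_x)b\ \dr t\,\dr z=0 .
\]
Integrate along chords, using (i). The endpoint terms are integrable by (ii) and \eqref{flux}. Since $b|_{x_d=0}$ is an arbitrary test function on $\R\times T^*\partial M$, we obtain (iii).
\end{proof}

The density $f$ has a probabilistic description. Start a particle with distribution $f(0,\cdot)$ and let it move along its chord. At the boundary let it choose among the outgoing chords with the same tangential momentum, with probabilities proportional to the outgoing fluxes of $f$ at that instant.

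By Lemma~\ref{l:meas}(iii) and induction on $J$, the density of particles with at most $J$ reflections is at most $f$. So the number of reflections up to a time $t_1$, integrated over the particles, is at most the flux of $f$ during $[0,t_1]$. This is finite by Lemma~\ref{l:meas}(ii) and \eqref{flux}. Thus almost no particle meets a dead end. The density of the particles at time $t$ is at most $f(t,\cdot)$ and has the same total mass, so it equals $f(t,\cdot)$.

\begin{proof}[Proof of Theorem~\ref{t:crit}]
We verify \eqref{long}. Let $\supp\hat\psi\subset[t_0,t_1]$ and $0<4\delta<t_0$. Take $\kappa(s)=\rho(\delta s)/\rho(0)$. Take $0\le\chi\le1$ vanishing on $M_{7c\delta}$ and equal to $1$ outside $M_{8c\delta}$. By Lemma~\ref{l:win},
\begin{equation}\label{cut}
\limsup h^{d-1}\big|\Tr\psi(P-\omega)-\Tr\chi^2(\kappa^2\psi)(P-\omega)\big|\lesssim\sqrt\delta .
\end{equation}
Fix $\delta$. Choose finitely many real symbols $q_i$, with supports of diameter at most $\varepsilon$, such that $\sum q_i^2\le\chi^2$ with equality near $M\times S$. Let $u^{(i)}$ and $f_i$ correspond to $Q=q_i(x,hD)$ in \eqref{wave}. Lemma~\ref{l:meas}(ii), applied to the row formed by these operators, gives
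\begin{equation}\label{sumf}
\sum_if_i\le C_\kappa/T\qquad\text{independently of }\varepsilon .
\end{equation}
Also,
\begin{equation}\label{pair}
h^{d-1}\Tr\chi^2(\kappa^2\psi)(P-\omega)=\sum_i\int\hat\psi(t)\big(u^{(i)}(t),u^{(i)}(0)\big)\,\dr t+o(1).
\end{equation}

For $|t|\le\delta$ the wave $u^{(i)}$ is free modulo $O(h^\infty)$, by Fact~\ref{f}(i). It is therefore microlocalised in the closure $Z_i$ of
\[
\{(x+sv(p),p):\ (x,p)\in\supp q_i,\ p\in S_{\mathrm{reg}},\ |s|\le2\delta\}.
\]
By Cauchy--Schwarz, the squared modulus of any limit of \eqref{pair} is at most
\begin{equation}\label{return}
C_{\kappa,\psi}\int_{t_0}^{t_1}\sum_i\int_{Z_i}f_i(t,z)\,\dr z\,\dr t .
\end{equation}
The inner integral is the mass of those particles of the $i$th family which start in $Z_i$ and lie in $Z_i$ at time $t$.

By \eqref{sumf} and \eqref{flux}, particles with more than $J$ reflections contribute $O(1/J)$ to \eqref{return}, uniformly in $\varepsilon$. Now fix $t$ and a nonperiodic starting point $z=(x,p)$ with $p\in S_{\mathrm{reg}}$. Trajectories from $z$ with at most $J$ reflections have finitely many possible positions at time $t$. None of these lies on the segment $\{(x+sv(p),p):|s|\le4\delta\}$, because $t>4\delta$ and $z$ is not periodic. For small $\varepsilon$, every $Z_i$ containing $z$ lies in an arbitrarily small neighbourhood of this segment, and so contains none of these positions.

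By \eqref{sumf} at time $0$ and dominated convergence, the contribution to \eqref{return} of particles with at most $J$ reflections tends to $0$ with $\varepsilon$. Letting $\varepsilon\to0$ and then $J\to\infty$ shows that \eqref{pair} tends to $0$. Letting $\delta\to0$ in \eqref{cut} gives \eqref{long}, and Proposition~\ref{p:red} completes the proof.
\end{proof}

\subsection{Periodic trajectories}\label{s:per}

We now prove Theorem~\ref{t:per}. The idea is to continue a family of periodic trajectories to zero frequency while keeping positions and momenta finite. The action of a periodic family is proportional to the frequency, whereas in this limit it vanishes like the square of the frequency.

\medskip\noindent\textbf{Step 1:} \emph{A formal family of periodic trajectories.}
We allow any eigenvalue $\sigma>0$ in place of $1$, multiplying all momenta by $\sqrt\sigma$. Consider trajectories in $gM$ with $k$ chords which are close to a given periodic one, and let $g$ vary as well. Denote their vertices by $gx_1,\dots,gx_{k+1}$, with $x_j\in\partial M$, and their momenta by $p_1,\dots,p_k$.

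Near $x_j$ write $\partial M$ as a graph, with coordinates $s_j\in\R^{d-1}$ and unit normal $n_j$. Let $\xi_j\in\R^{d-1}$ be the restriction of $g^Tp_j$, or equally of $g^Tp_{j-1}$, to $T_{x_j}\partial M$. By transversality, $(s_j,\xi_j,\sigma,g)$ are smooth local coordinates on the family for each $j$. We call them the \emph{$j$th chart}. The transition maps are symplectic for fixed $\sigma$ and $g$, so they have Jacobian $1$. The variables $(s_j,p_j,g)$ are also local coordinates.

Suppose that the theorem fails. Countably many of these families cover all periodic trajectories. In one of them, therefore, the equation $(s_{k+1},\xi_{k+1})=(s_1,\xi_1)$ holds on a set of positive measure. Choose a density point of this set, and replace all functions by their Taylor series there. A smooth function vanishing on a set has zero Taylor series at its density points. So the equation becomes an identity in the fraction field $\KK$ of the ring of complex formal power series.

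Let $\FF_0\subset\KK$ be the fraction field of the series in $g$ alone, and $\FF_j\subset\KK$ that of the series in $s_j$ alone. Thus $x_j,n_j\in\FF_j^d$. Derivations of $\KK$ will always be $\KK$-linear combinations of partial derivatives, so they obey the chain rule. Put
\[
W_j:=\sum_{i<j}p_i\cdot g(x_{i+1}-x_i),\qquad W:=W_{k+1}.
\]
At fixed $g$ the reflection law and periodicity give $\dr W=\sum_i\dr p_i\cdot g(x_{i+1}-x_i)$. Each chord is parallel to $\nabla\sigma(p_i)$, so Euler's identity turns this into $\dr W=W\,\dr\sigma/(2\sigma)$. Since $W>0$ at the base point,
\begin{equation}\label{action}
W^2/\sigma\in\FF_0\setminus\{0\}.
\end{equation}

\medskip\noindent\textbf{Step 2:} \emph{The inductive statement.}
We claim that for $j=1,\dots,k+1$ there are a subring $\OO\subset\KK$ and a non-archimedean absolute value on $\KK$ such that
\begin{enumerate}[(a)]
\item $|\cdot|\le1$ on $\OO$, and $|\sigma|<1$;
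\item $\OO$ contains $\sigma$, $W_j/\sigma$ and the field $\mathbb E_j:=\FF_0\FF_j(\xi_j)$;
\item $\OO$ is stable under the partial derivatives of the $j$th chart.
\end{enumerate}
By (a), the nonzero elements of any subfield of $\OO$ have absolute value $1$. For $j=k+1$ the claim gives $|W^2/\sigma|\le|\sigma|<1$, contradicting \eqref{action}. So it suffices to prove the claim.

We use two standard observations. A non-archimedean absolute value on a subfield extends to $\KK$. Also, adjoining to $\OO$ the inverses of its elements of absolute value $1$ preserves (a) and (c).

For $j=1$ take $\OO=\mathbb E_1[\sigma]$ with the $\sigma$-adic absolute value. Now assume the claim for some $j\le k$.

\medskip\noindent\textbf{Step 3:} \emph{The outgoing momentum.}
We have $F(p_j,\sigma)=0$ for one of the factors $F$ in Definition~\ref{d:mat}. If $G=\mathrm{SO}(d)$ we take $F$ to be the whole determinant. The polynomial $F$ is homogeneous when $\sigma$ is given weight two.

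Put $\nu:=g^{-T}n_j$. Then $p_j=p^0+\zeta\nu$, where $\zeta\in\KK$, and $p^0\in\mathbb E_j^d$ depends linearly on $\xi_j$. As a polynomial in $\zeta$, $F(p^0+\zeta\nu,\sigma)$ has coefficients in $\mathbb E_j[\sigma]$ and leading coefficient $F(\nu,0)\in\mathbb E_j$. The latter is nonzero by ellipticity at the real base point. Hence $|\zeta|\le1$.

The components of $\xi_j$ are algebraically independent over $\FF_0\FF_j$, and $F(\cdot,0)$ is square-free. By Gauss's lemma, $F(p^0+\zeta\nu,0)$ and its $\zeta$-derivative are coprime as polynomials over $\mathbb E_j$. Put $e:=\nabla_pF(p_j,\sigma)$. Evaluating B\'ezout's identity at $\zeta$ and using $|\sigma|<1$, we obtain
\[
|\nu\cdot e|=1 .
\]
If $G=\mathrm{SO}(d)$, the same argument with the polynomial $\nabla_pF\cdot\nabla_pF$ gives $|e\cdot e|=1$.

Adjoin to $\OO$ the elements $\zeta$ and $(\nu\cdot e)^{-1}$, and also $(e\cdot e)^{-1}$ if $G=\mathrm{SO}(d)$. Properties (a)--(c) persist, the last by implicit differentiation of $F(p_j,\sigma)=0$.

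The $j$th chord is parallel to $e$, so for some $t\in\KK$
\begin{equation}\label{chord}
x_{j+1}-x_j=t\,g^{-1}e,\qquad W_{j+1}-W_j=t\,p_j\cdot e=-2\sigma t\,\partial_\sigma F(p_j,\sigma).
\end{equation}

\medskip\noindent\textbf{Step 4:} \emph{A derivation which fixes the chord.}
At this stage we know nothing about the absolute value on $\FF_{j+1}$. The parameter $g$ allows us to change $\sigma$ without moving $x_{j+1}$.

Let $\dot p,\dot e\in\OO^d$ be the partial derivatives of $p_j,e$ with respect to $\sigma$ in the $j$th chart. Put
\[
Y:=\frac{\dot e\,\nu^T}{\nu\cdot e}\quad\text{if }G=\mathrm{GL}(d,\R),\qquad
Y:=\frac{\dot e\,e^T-e\,\dot e^T}{e\cdot e}\quad\text{if }G=\mathrm{SO}(d).
\]
The matrix $Y$ has entries in $\OO$ and belongs to the Lie algebra of $G$, and $\dot e-Ye$ is parallel to $e$. In the coordinates $(s_j,p_j,g)$ define a derivation $\partial$ by
\[
\partial s_j=0,\qquad\partial p_j=\dot p,\qquad\partial g=Yg .
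\]
Then $\partial\sigma=1$ and $\partial e=\dot e$. The values of $\partial$ on the coordinates of the $j$th chart lie in $\OO$, so $\partial\OO\subset\OO$.

The vector $\partial(g^{-1}e)=g^{-1}(\dot e-Ye)$ is parallel to $g^{-1}e$. By \eqref{chord}, so is $\partial x_{j+1}$. But $\partial x_{j+1}$ is also tangent to the boundary, so it vanishes by transversality. Thus $\partial$ annihilates the field $\FF_j\FF_{j+1}$.

Let $\BB$ be the ring generated by $\OO$ and this field. The identities
\[
t=\frac{n_j\cdot(x_{j+1}-x_j)}{\nu\cdot e},\qquad
n_{j+1}\cdot g^{-1}e=\frac{n_{j+1}\cdot(x_{j+1}-x_j)}t
\]
and transversality show that $t$ and $n_{j+1}\cdot g^{-1}e$ are units of $\BB$. Hence $W_{j+1}/\sigma\in\BB$ by \eqref{chord}. Clearly $\xi_{j+1}\in\BB^{d-1}$.

Let $D$ be a partial derivative of the $j$th chart. Differentiating \eqref{chord} and using $n_{j+1}\cdot Dx_{j+1}=0$ gives
\[
Dt=-\frac{n_{j+1}\cdot\big(Dx_j+tD(g^{-1}e)\big)}{n_{j+1}\cdot g^{-1}e}\in\BB .
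\]
So $Dx_{j+1}\in\BB^d$, and $D\BB\subset\BB$ by the chain rule. The Jacobian matrix of the transition to the next chart has entries in $\BB$ and determinant $1$. Consequently $\BB$ is also stable under the partial derivatives of the $(j+1)$st chart.

\medskip\noindent\textbf{Step 5:} \emph{A new absolute value.}
Every $b\in\BB$ is a finite linear combination of elements of $\OO$ with coefficients annihilated by $\partial$. Hence $\sup_m|\partial^mb|<\infty$. Since $|m!|=1$ and $|\sigma|<1$, the formula
\[
\Theta(b)(y):=\sum_{m\ge0}\frac{\partial^mb}{m!}\,(y-\sigma)^m
\]
defines a power series in $y$ with bounded coefficients in the completion $\widehat\KK$. The map $\Theta$ is a ring homomorphism and carries $\partial$ to $\dr/\dr y$. It is injective, because $\Theta(b)(\sigma)=b$.

Put $\phi(b):=\Theta(b)(0)$. Then $\phi:\BB\to\widehat\KK$ is a homomorphism, $\phi(\sigma)=0$, and
\begin{equation}\label{inj}
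\phi(\partial^mb)=0\ \text{ for all }m\ge0\quad\Longrightarrow\quad b=0 .
\end{equation}

Now let $D^\gamma$ denote the iterated partial derivatives of the $(j+1)$st chart. With one indeterminate for each coordinate, define the ring homomorphism
\[
\Psi(b):=\sum_\gamma\phi(D^\gamma b)\,\frac{y^\gamma}{\gamma!}.
\]
Each $\partial^mb$ is a $\BB$-linear combination of the $D^\gamma b$, so $\Psi$ is injective by \eqref{inj}. Let $y_\sigma$ be the indeterminate corresponding to $\sigma$. The formula
\[
|b|':=\exp\big(-\operatorname{ord}_{y_\sigma}\Psi(b)\big)
\]
defines a non-archimedean absolute value on the fraction field of $\BB$, which we extend to $\KK$.

We have $|\cdot|'\le1$ on $\BB$, and $|\sigma|'<1$ because $\Psi(\sigma)=y_\sigma$. If $b\ne0$ lies in the ring generated by $\FF_0$, $\FF_{j+1}$ and $\xi_{j+1}$, then $\Psi(b)$ is nonzero and independent of $y_\sigma$, so $|b|'=1$. Adjoining the inverses of all such $b$ to $\BB$ gives a ring which satisfies (a)--(c) for $j+1$. This completes the induction and the proof of Theorem~\ref{t:per}.\qed

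\subsection{Putting things together}

Parts (b) and (c) of Theorem~\ref{t:main} follow from Theorems~\ref{t:crit} and~\ref{t:per}.

For (a), fix $M$. The materials for which \eqref{weyl} fails form a Borel set, since the eigenvalues depend continuously on the material. Rotating the body is equivalent to applying the inverse rotation to the material. By (b), this set therefore meets the $\mathrm{SO}(d)$-orbit of each material of crystalline type in a Haar null set. Almost every material is of crystalline type, by Proposition~\ref{p:cryst} below, and Lebesgue measure on materials is rotation invariant. Fubini's theorem gives (a).\qed

\section{Explicit examples}\label{s:ex}

\subsection{Crystals}

A cubic crystal with elastic constants $C_{11},C_{12},C_{44}$ has symbol
\begin{equation}\label{cubic}
A(p)=\mu\,(p\cdot p)\,I+m\,pp^T+\epsilon\operatorname{diag}(p_1^2,\dots,p_d^2),
\end{equation}
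where $\mu=C_{44}$, $m=C_{12}+C_{44}$ and $\epsilon=C_{11}-C_{12}-2C_{44}$. It is isotropic exactly when $\epsilon=0$.

\begin{prop}\label{p:cryst}
In every dimension, the materials which are not of crystalline type lie in a proper algebraic subset. For $d=3$, every cubic crystal with $\epsilon\ne0$ is of crystalline type.
\end{prop}

\begin{proof}
Coprimality of two forms of given degrees is a Zariski open condition, so the first claim needs only one example. Take \eqref{cubic} with $\mu=1$, $m=0$ and $\epsilon$ large. Then $\det A$ is the product of the pairwise coprime square-free forms $q_i=p\cdot p+\epsilon p_i^2$. On $\{q_i=0\}$ we have $\nabla q_i\cdot\nabla q_i=4(\epsilon+\epsilon^2)p_i^2$, which vanishes identically on no component.

Now let $d=3$, and let $e_1,e_2,e_3$ be the elementary symmetric functions of $y_i=p_i^2$. Then
\[
\det A=\mu^2(\mu+m+\epsilon)\,e_1^3+\mu\epsilon(\epsilon+2m)\,e_1e_2+\epsilon^2(\epsilon+3m)\,e_3 .
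\]
Since $\epsilon+3m=C_{11}+2C_{12}+C_{44}>0$, this cubic in $y$ is not divisible by $e_1$. A repeated factor of a symmetric cubic form must be a multiple of $e_1$, so the cubic is square-free. By ellipticity it has no factor $y_i$. Hence $\det A$ is square-free in $p$.

Suppose that $\nabla\det A\cdot\nabla\det A$ vanishes on a component of the projective curve $\det A=0$. The dual of this component lies in the conic $\{v\cdot v=0\}$. By biduality the component is a line or the conic $\{p\cdot p=0\}$. The first is impossible, because every line in $\mathbb{CP}^2$ has a real point. The second has just been excluded.
\end{proof}

Thus a smooth body of any prescribed shape, cut from an anisotropic cubic crystal at a random orientation, satisfies \eqref{weyl} with probability one.

\subsection{Convex analytic isotropic bodies}

For an isotropic material, $e\cdot e$ in Step~3 is a multiple of $\sigma$, which is why rotations do not suffice there. For the following class no parameter is needed. The corresponding statement for billiards without branching is due to Vassiliev \cite{Va}.

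\begin{prop}\label{p:conv}
If $\partial M$ is real-analytic with positive definite second fundamental form, then \eqref{weyl} holds for every isotropic material and all four sets of boundary conditions.
\end{prop}

\begin{proof}
Each of the two wave speeds $c_i$ gives a billiard map $\beta_i$ of the set $\{y_i\ge0\}\subset T^*\partial M$, where $y_i=c_i^{-2}-|\xi|^2$. This map is a subanalytic homeomorphism, analytic and symplectic in the interior. Near the glancing hypersurface $y_i=0$ it has the standard form \cite{Me}
\begin{equation}\label{glance}
\gamma(z)=z+b(z)\sqrt y\,H_{-y}(z)+O(y),\qquad y\circ\gamma=y+O(y^{3/2}),
\end{equation}
with $y=y_i$ and $b>0$ smooth. Here $H$ denotes the Hamiltonian vector field. The form \eqref{glance} and the sign of $b$ are preserved by symplectic changes of variables, and by multiplication of $y$ by a positive function. Under composition the coefficients $b$ add.

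If periodic points have positive measure, then some composition of the $\beta_i$ has a fixed set of positive measure in its open domain of definition. By analyticity it is the identity on a connected component $U$ of that domain. The set $U$ is bounded and subanalytic, and at each point of $\partial U$ at least one factor is glancing. Hence $\partial U$ contains a piece of analytic hypersurface $\{y=0\}$, with $\{y>0\}\subset U$ nearby, along which the set of glancing factors is constant and nonempty.

The other factors extend analytically across the corresponding hypersurfaces. Conjugating the glancing factors by them, we write the composition as $\Phi\circ\gamma$, where $\Phi$ is an analytic symplectic map and $\gamma$ has the form \eqref{glance} with $b>0$. Then $\gamma=\Phi^{-1}$ is smooth up to $y=0$, which contradicts \eqref{glance}. So periodic points have measure zero, and Theorem~\ref{t:crit} applies.
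\end{proof}

\end{document}
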